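\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{oq}
\newcommand{\que}{\refstepcounter{oq}\par\smallskip{\bf \theoq.}~}
\newcommand{\head}[1]{\par\smallskip\noindent{\bf #1.}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sub}{\textsc{Sub}}
\newcommand{\Vect}{\textsc{Vec}}
\newcommand{\Int}{\textsc{Int}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Soc}{Soc^*}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Graph isomorphism, color refinement, and permutation groups:\\
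A subpolynomial bound for the depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Color refinement, the basic routine of isomorphism testing, may need a linear number of rounds, and predicting its outcome is \textsf{P}-complete. We prove that the isomorphism problem itself has much smaller depth. Isomorphism of $n$-vertex graphs can be decided deterministically in space
$2^{O((\log n)^{9/10}\log\log n)}=n^{o(1)}$,
and hence by uniform circuits of bounded fan-in and depth $n^{o(1)}$. The same bound holds for isomorphism of strings under an arbitrary permutation group. It follows that Graph Isomorphism is not \textsf{P}-hard unless every problem in \textsf{P} can be solved in space $n^{o(1)}$.

The algorithms of Luks and Babai pass through long chains of subgroups. We shorten these chains by a precision-doubling method for stabilizers in linear representations, by a structure theorem for permutation groups with subnormal point stabilizers, and by pointer jumping between Babai's local certificates. The proof uses the classification of finite simple groups.
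\end{abstract}

\section{Introduction}

The \emph{depth} of a computation is the number of steps that must be made one after another when arbitrarily many may be made at once. Up to a polynomial, depth is the same resource as the work space of a sequential machine \cite{Borodin,FW}. This paper is about the depth of Graph Isomorphism.

The natural parallel approach to this problem is \emph{color refinement}, in which all vertices repeatedly and simultaneously update their colors from the colors of their neighbors. Its $d$-dimensional version is the Weisfeiler-Leman algorithm. On graph classes where a fixed dimension and logarithmically many rounds suffice, this gives isomorphism tests of polylogarithmic depth \cite{GV}. Krebs and Verbitsky \cite{KV} showed how far the general case is from this. Color refinement can need $(1-o(1))n$ rounds to separate two $n$-vertex graphs, and two different rooted universal covers can agree up to depth $(2-o(1))n$.

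The group-theoretic algorithms are deep as well. The algorithm of Luks \cite{Luks82} treats the orbits of a group one at a time, and each orbit may shrink the group. The quasipolynomial algorithm of Babai \cite{Babai} inherits this loop, calls the Weisfeiler-Leman algorithm, and grows its local certificates step by step. Trying all bijections takes space $O(n\log n)$, and we know of no published algorithm for general graphs that works in space $n^{1-\varepsilon}$. On the other side, the strongest known hardness result is for the class \textsf{DET} \cite{Toran}. Whether the problem is \textsf{P}-hard or has a fast parallel solution is an old question, even for bounded degree \cite{GHR}.

We show that the long chains can be avoided: \emph{isomorphism of $n$-vertex graphs is decidable in deterministic space, and in depth,}
\begin{equation}\label{eq:main}
2^{O((\log n)^{9/10}\log\log n)}.
\end{equation}
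The algorithm finds an isomorphism and generators of the automorphism group, and it solves the more general String Isomorphism problem. Our bound for its sequential running time is only $\exp(n^{o(1)})$.

\head{Relation to color refinement}
Deciding whether color refinement separates two graphs is \textsf{P}-complete \cite{Grohe}, and so is deciding whether two graphs have a common cover \cite{KV}. The bound $n^{o(1)}$ is stable under logspace reductions. Thus, unless all of \textsf{P} has subpolynomial space complexity, these two problems, which serve as relaxations of isomorphism, need more space than isomorphism itself.

\head{Outline of the proof}
We compute the stabilizer of a string in a permutation group. The proof has three parts, each using the previous one.

The first part treats stabilizers in linear representations. Here the long chain is the series of layers of a module under a normal $p$-subgroup $N$. We record how the successive stabilizers in $N$ move the given object. These records can be stabilized at half the precision, and once this is done, the rest is a short computation in the quotient by $N$.

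The second part treats groups without large alternating sections. We impose the string on all orbits at once, layer by layer. At each layer an orbit either splits, in one of several senses, or its constraint can be imposed using the first part. The reason is that the group is close to nilpotent modulo normal subgroups whose supports can be handled recursively.

The third part removes the large alternating sections. When a local certificate fails to close up after one step, it reveals an asymmetry of an alternating section or an almost bijective link to another one. Links can be composed, so logarithmically many such steps suffice.

\head{Related work}
The depth of refinement is now well understood. Color refinement can take exactly $n-1$ rounds \cite{KM}. For fixed $d\ge2$, the $d$-dimensional algorithm takes $\Theta(n^{d-1})$ rounds in the worst case; see D\"oring and Neuen \cite{DN} and Curticapean, Liu, Neuen, and Seppelt \cite{CLNS}. The time bound for isomorphism has recently been improved in \cite{HJ,TimeA,TimeB}. Pham, Palem, and Rao \cite{PPR} run Babai's algorithm in polynomial parallel time, and Levet \cite{Levet} parallelizes Luks's algorithm for very small graphs. Polylogarithmic depth is known for special classes, among them planar graphs \cite{DLNTW}, graphs of bounded treewidth \cite{ES}, and graphs with bounded color classes \cite{Luks86}.

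We build on the \textsf{NC} algorithms for permutation groups of Babai, Luks, and Seress \cite{BLS} and Kantor, Luks, and Mark \cite{KLM}. We also use several known ideas: Luks's halving of orbits \cite{Luks82} and his use of Clifford theory for matrix groups \cite{Luks92}, Zemlyachenko's valence reduction \cite{ZKT}, Babai's local certificates and Design Lemma \cite{Babai}, and Bor\r{u}vka's merging of components. The first part was suggested by Hensel lifting, by the use of derivatives in shift equivalence testing \cite{DOS}, and by the recursion along a normal series in \cite{FIMSS}.

\head{Organization of the paper}
Section~\ref{s:prelim} collects the tools. The three parts occupy Sections \ref{s:linear}, \ref{s:small}, and~\ref{s:giants} and give Theorems \ref{thm:tame}, \ref{thm:small}, and~\ref{thm:main}, the last being the main result. Section~\ref{s:open} lists open problems.

\section{Permutation groups and parallel reductions}\label{s:prelim}

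\subsection{Basic definitions and facts}

Groups are finite, act on the left, and are given by generators. We write $K_\omega$ for a stabilizer and $K^\Delta$ for the group induced on an invariant set $\Delta$. A \emph{section} is a quotient of a subgroup. The \emph{width} of a group is the largest $m$ such that $\Alt(m)$ is a section of it. The \emph{giants} on a set are its alternating and symmetric groups. A group is \emph{semisimple} if it is a direct product of nonabelian simple groups. The largest nilpotent and the largest semisimple normal subgroups of $K$ are $\Fit(K)$ and $\Soc(K)$.

A \emph{string} is a coloring of the domain. \emph{String Isomorphism} asks for the set $\{g\in K: gx=y\}$, which is empty or a coset. A problem of this form is a \emph{transporter problem}, and the case $x=y$ is a \emph{stabilizer problem}. We often use two reductions. By \emph{doubling}, a transporter problem for $K$ is solved by the stabilizer of the pair $(x,y)$ in $K\wr C_2$. By \emph{branching over} a subgroup $R$, a problem for $K$ becomes $|K:R|$ simultaneous transporter problems for $R$.

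Logarithms are binary, and $n$ is the degree of the original input, assumed large. Put
\[
r=2^{\lceil(\log n)^{1/10}\rceil},\qquad m_0=r^4,\qquad \mu=r^5,\qquad k=2^{\lceil(\log n)^{1/5}\rceil}.
\]
Every fixed power of $\log n$ is less than $r$, and every fixed power of $r$ is less than $k$.

We describe a parallel algorithm. An operation is \emph{elementary} if it takes time $2^{O(\sqrt{\log n})}$ with $\exp(2^{O(\sqrt{\log n})})$ processors. This covers every \textsf{NC} algorithm on data of the latter size. A \emph{round} consists of elementary operations and simultaneous subroutine calls. Calls will be nested at most $2^{O(\sqrt{\log n})}$ deep, so the bound for the number of processors holds for the whole algorithm. It therefore suffices to count rounds.

Linear algebra \cite{Mulmuley} is elementary, and so is the splitting of commutative semisimple algebras over our small prime fields by Berlekamp's method. For permutation groups, the following are in \textsf{NC}: order, membership, normal closures, pointwise stabilizers, and composition factors, including the natural actions of large alternating ones \cite{BLS}; finding and conjugating Sylow subgroups \cite{KLM}. Pointwise stabilizers also give kernels and preimages for actions on listed sets, and elements with prescribed values on a set. A transitive group of degree $a$ has at most $a^{\log a}$ block systems, and we can list them.

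We use standard results of Clifford, Frattini, Thompson, and Wielandt \cite{Aschbacher,LS}, and the following facts.

\begin{description}
\item[(F1)] A primitive group of degree $b>24$ has order at most $b^{1+\log b}$ or is a \emph{Cameron group} \cite{Maroti}. The latter lies between $\Alt(a)^j$ and $\Sym(a)\wr\Sym(j)$ and acts on $j$-tuples of $s$-subsets, one from each of $j$ \emph{natural sets} of size $a\ge2s$.
\item[(F2)] If $a\ge10$ and $s\le a/3$, a subgroup of $\Alt(a)$ of index less than $\binom as$ lies between the pointwise and the setwise stabilizer of a set of fewer than $s$ points \cite[Theorem 5.2A]{DM}.
\item[(F3)] A subdirect product of nonabelian simple groups is a direct product of diagonal subgroups (Scott's lemma).
\item[(F4)] A simple group has two generators, and its outer automorphism group has derived length at most 3. A 6-transitive group is a giant. Proper subgroups of a simple classical group with natural module $V$ have index $|V|^{\Omega(1)}$. See \cite{DM,KL}.
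\item[(F5)] A $q$-subgroup of $\mathrm{GL}(V)$, where the prime $q$ is not the characteristic, has order $|V|^{O(1)}$ \cite{Wolf}. A solvable group of order at most $2^\lambda$ has derived length $O(\log\lambda)$ \cite{Glasby}.
\item[(F6)] Let a group $H$ of degree $b$ map onto $\Sym(t)$, where $t>\max(8,2+\log b)$. If the stabilizer of each point of a set $U$ maps onto a giant, then so does the pointwise stabilizer of $U$ (the Unaffected Stabilizer Theorem \cite{Babai}).
\end{description}

\subsection{Towers}

A \emph{tower} is a permutation group whose point stabilizers are subnormal. All towers given to our subroutines have degree at most $2^\mu$ and width at most $m_0$. On each orbit of a tower there is a chain of block systems in which the stabilizer of a block acts on its children as a regular simple group. We speak of the \emph{steps} of the chain. The kernels on the successive levels form a normal series with at most $\mu$ factors, each a direct product of simple groups.

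\begin{lemma}\label{lem:tower}
Let $K$ be a tower.
\begin{enumerate}
\item[\bf 1.] Subgroups of $K$, restrictions to invariant sets, actions on the orbits of normal subgroups, and $K\wr C_2$ are towers. The length of an orbit of a subgroup divides the length of the $K$-orbit containing it.
\item[\bf 2.] If $N$ is $\Soc(K)$ or a Hall subgroup of $\Fit(K)$, then $K/N$ acts faithfully on the $N$-orbits. Computing $N$ is elementary.
\item[\bf 3.] Intersecting a subgroup with a normal subgroup is elementary. So is evaluating a representation given on generators of the simple direct factors of the layers of the series above.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows by taking intersections and images of subnormal series.

For Part 2, the kernel of the action induces on an $N$-orbit a group $NC$, where $C$ is a subnormal point stabilizer. If $N$ is nilpotent, then $NC$ and $C$ have the same nilpotent residual by Wielandt's theorem, so this residual is trivial. The kernel is then nilpotent and involves the same primes as $N$. If $N$ is semisimple, it acts regularly, and $C$ centralizes it and is trivial. The kernel is then semisimple. In both cases it equals $N$. We find $N$ by testing the kernels of all block systems on each orbit.

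For Part 3, let $K_i$ be the series. We obtain $H\cap NK_{i+1}$ from $H\cap NK_i$ as the kernel of a homomorphism to $K_i/(N\cap K_i)K_{i+1}$, which is a product of small simple groups. An element is written in the chosen generators layer by layer.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $K$ act transitively on $\Delta$ with subnormal stabilizer $C$. Every composition factor $M$ of $\F_p^\Delta$ is completely reducible under $C$, has a nonzero $C$-fixed vector, and embeds in $\F_p^\Delta$. Every chief factor of $K^\Delta$ that is a $p$-group is such a composition factor.
\end{lemma}

\begin{proof}
Complete reducibility is Clifford's theorem. Let $C\le K_1\lhd K$. Some $K_1$-constituent of $M$ is conjugate to a composition factor of $\F_p^{K_1/C}$, and all conjugates of a constituent are submodules of $M$. Induction gives the fixed vector, hence a $C$-fixed functional, hence the embedding. Finally, the kernel of a step of order $p$ is a submodule of the permutation module on the parent blocks.
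\end{proof}

\begin{lemma}\label{lem:index}
Let $G$ act on $\Lambda$ with subnormal stabilizers. Let $G$ also act affinely on an $\F_p$-space $M$ whose composition factors all occur in $\F_p^\Lambda$. If the stabilizer $H$ of $0\in M$ has the same orbits on $\Lambda$ as $G$, then $|G:H|$ is a power of $p$.
\end{lemma}

\begin{proof}
Passing first to the stabilizer of $0$ in an irreducible quotient, we may assume by induction that $M$ is irreducible and $H\ne G$. The translations induced by $G$ form a submodule. If it is nonzero, then $|G:H|=|M|$. Suppose it is zero, so that the induced affine group $\bar G$ has a faithful linear part.

Choose an orbit $G/C$ in whose permutation module $M$ occurs. The group $\bar C$ acts by translations on the affine space $M/[M,C]$, whose linear part is $M^C\ne0$. We claim that these translations are zero. Let $Y$ be a minimal normal subgroup of $\bar G$, so $M^Y=0$. If $Y$ is abelian, it is a $p'$-group. It has a unique fixed point in the affine space $M$, and $\bar G$ fixes this point, which proves the claim. Otherwise each simple factor of $Y$ lies in the subnormal group $\bar C$ or centralizes it. The translation vectors, viewed in $M^C$, are fixed by factors of both kinds and thus vanish.

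So there is a nonconstant $C$-invariant affine function $f$ on $M$. The function $gC\mapsto f(g^{-1}0)$ is $H$-invariant. It is not constant, because the orbit of $0$ spans $M$ affinely. This contradicts the assumption on $H$.
\end{proof}

\section{Stabilizers in linear representations}\label{s:linear}

\subsection{Three problems}

For a tower $K$ we consider three problems, each posed for an arbitrary subgroup of $K$. The problems $\Sub(K)$ and $\Vect(K)$ are the transporter problems for two subspaces and for two vectors of a module $V$ over a prime field $\F_p$, $p\le2^\mu$. The problem $\Int(K)$ is to intersect two cosets. Let $D\ge2^\mu$ bound the dimension. We will always have $\log D=2^{O(\sqrt{\log n})}$.

Adding one coordinate reduces $\Vect$ to $\Sub$, and also shows that $\Vect$ covers affine actions. In particular, it finds the \emph{kernel} $\{g:\delta(g)=0\}$ of a \emph{cocycle}, that is, of a map with $\delta(gh)=\delta(g)+g\delta(h)$.

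\begin{lemma}\label{lem:transl}
If $K$ acts affinely and $N\lhd K$ acts by translations, then a transporter problem for two points reduces to one call of $\Vect(K/N)$.
\end{lemma}

\begin{proof}
Solve the problem modulo the translations of $N$. Correct the representative and the generators by elements of $N$, using linear algebra, and add the kernel of the action of $N$.
\end{proof}

\begin{lemma}\label{lem:split}
Suppose that $V$ has an invariant filtration, or a direct decomposition whose summands are permuted by $K$. Then $\Sub(K)$ reduces to one round of calls of $\Sub(K)$ on single factors or summands, followed by $O(\log D)$ rounds of $\Int(K)$ and of $\Vect(K)$ in dimension $O(D^2)$. For a direct decomposition, $\Vect(K)$ reduces likewise to single summands, followed by $\Int(K)$ only.
\end{lemma}

\begin{proof}
Let $V'$ be a submodule. Solve the problem for the intersections with $V'$ and for the images in $V/V'$, and intersect the answers. The subspaces with a given intersection and image form an affine space, so one call of $\Vect$ remains. For vectors in a direct sum this last call is not needed.

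For a filtration, apply this at the middle term and recurse. For a decomposition, if an orbit contains more than half of the summands, branch over the kernel of a primitive action on blocks of this orbit. By (F1) its index is $2^{(\log D)^{O(1)}}$. The summands can now be divided into three invariant parts, each containing at most half of them.
\end{proof}

\subsection{Normal $p$-subgroups}

\begin{lemma}\label{lem:newton}
Let $N$ be a normal $p$-subgroup of $K$ such that $K/N$ is faithful on the $N$-orbits. Then $\Sub(K)$ in characteristic $p$ reduces in $(\log D)^{O(1)}$ rounds to $\Sub(N\times N)$ and $\Sub(K/N\times K/N)$ in characteristic $p$ and dimension $D^{O(\mu)}$.
\end{lemma}

\begin{proof}
By doubling, and by branching over a subgroup of index 2 in the calls, it suffices to find the stabilizer $S$ of a subspace $U$ with calls for $N$ and $K/N$. Put $V_0=V$ and $V_{a+1}=[V_a,N]$. Then $V_c=0$ for a power of two $c$ with $D\le c<2D$. Let
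\[
N_a=\{h\in N:(h-1)V_b\subseteq V_{a+b}\text{ for all }b\}.
\]
These subgroups are normal in $K$, with $N_0=N_1=N$, $[N_a,N_b]\le N_{a+b}$, and $N_a^p\le N_{2a}$.

\step{Systems and marks}
An \emph{interval} is a set $I=[a,b)$ of nonnegative integers. A \emph{system} $\cA$ consists of groups $\cA(I)$ and of homomorphisms $\cA[a',b')\to\cA[a,b)$ for $a\le a'$, $b\le b'$, compatible with composition. We require that $\cA[a,a)=1$ and that the sequences
\[
1\to\cA[b,b')\to\cA[a,b')\to\cA[a,b)
\]
be exact. The last map need not be onto. A \emph{mark} is a group $H$ with a normal series $H=H_0\ge H_1\ge\cdots$ and with compatible embeddings of the groups $H[a,b)=H_a/H_b$ into a system $\cE$.

The first mark is $U$, with $U_a=U\cap V_a$ and $\cE[a,b)=V_a/V_b$. Further marks will be added in \emph{batches}. Let $G_u$ consist of those $g\in K$ that, batch after batch, preserve $H(I)$ for all marks $H$ and all $|I|\le u$. We say that they preserve the marks \emph{to precision $u$}. This makes sense because each system will have the following property.
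\begin{description}
\item[$(*)$] The elements that preserve the earlier batches to precision $u$ act on the terms with $|I|\le u$, compatibly with the maps. They include $N_u$, which acts trivially.
\end{description}

Every further mark has the following form. Take a system $\cA$ of $\F_p$-spaces with property $(*)$ and an interval $J$ of length $\ell$, renumbered to be $[\ell,2\ell)$. Put
\[
\cE[a,b)=\cA([a,b)\cap J)\rtimes\bigl(N_{\min(a,\ell)}\cap G_u\bigr)/N_{\min(b,\ell)},\qquad u=|[a,b)\cap J|,
\]
where $G_u$ refers to the earlier batches and $G_0=K$. Thus $N$ occupies the degrees below $\ell$ and $\cA$ the next $\ell$ degrees. With conjugation on the second factor, $(*)$ holds. The mark is a subgroup $H\le\cE[0,2\ell)$, and $H_a$ is the kernel of $H\to\cE[0,a)$. We call $\ell$ its \emph{half-length}. Preserving it to precision $2\ell$ just means preserving $H$.

\step{Doubling the precision}
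Fix a mark $H$ and $u\ge1$, with $u\le\ell$ unless $H$ is the first mark. If $I\subseteq[u,\infty)$ and $|I|\le u$, then $\cE(I)$ is elementary abelian, and we put $\cQ(I)=\cE(I)/H(I)$. The group $H$ acts on $\cQ(I)$ through its projection to $N/N_\ell$; the first mark acts trivially.

For $J\subseteq[u,2u)$ let $\cD(J)$ be the space of sequences of cocycles
\[
f_a:H_a\to\cQ(a+J),\qquad a\ge0,
\]
such that the restriction of $f_a$ to $H_{a+1}$ equals $f_{a+1}$ followed by the map $\cQ(a+1+J)\to\cQ(a+J)$. Exactness passes from $\cE$ to $\cQ$, since the maps $H[a,b')\to H[a,b)$ are onto, and from $\cQ$ to $\cD$. So $\cD$ is a system on the subintervals of $[u,2u)$. Iterating the condition shows that $f_a$ vanishes on $H_{a+|J|}$, so $f_a$ is a function on $H[a,a+|J|)$. Hence $\cD$ has property $(*)$, with the batch of $H$ counted as earlier.

Let $g$ preserve the batches before $H$ to precision $2u$, and $H$ to precision $u$. The groups $H[a,a+2u)$ and $gH[a,a+2u)$ have the same image in $\cE[a,a+u)$ and the same intersection with $\cE[a+u,a+2u)$. So for each $h$ in the first group there is a unique $f_a(h)\in\cQ[a+u,a+2u)$ with $f_a(h)h$ in the second. The $\cA$-component of $h$ centralizes $\cE[a+u,a+2u)$: if the latter has a nontrivial $N$-part, then $[a,a+2u)\cap[\ell,2\ell)$ is shorter than $u$, and $(*)$ applies. Therefore $\delta(g)=(f_a)$ lies in $\cD[u,2u)$. The map $\delta$ is a cocycle, and $\delta(g)=0$ exactly if $g$ preserves $H$ to precision $2u$.

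Taking direct sums over the marks of a batch, we pass from $G_u$ to $G_{2u}$ by one cocycle per batch.

\step{Going down}
For $w=c,c/2,\dots,2$ we define a list of marks, and let $S(w)$ be the group $G_w$ for this list. For $w=c$ there is only the first mark, and $S(c)=S$.

Let $w\ge4$, and suppose that all half-lengths are at least $w/2$. Put $u=w/2$ and $\ell=w/4$. Cutting $[u,2u)$ into halves splits each cocycle between $G_u$ and $G_{2u}$ into two, by exactness. We get a chain
\[
G_u=P_0\ge P_1\ge\dots\ge P_\tau=S(w),\qquad \tau=O(\log c).
\]
Here $P_{t+1}$ is the kernel of a cocycle $\delta_t:P_t\to B_t$, and $B_t$ is the term of a system at an interval of length $\ell$. The new batch consists of the marks
\[
H^t=\{(\delta_t(h),hN_\ell):h\in P_t\cap N\},\qquad t<\tau,
\]
of half-length $\ell$. Thus $S(w/2)$ consists of the elements of $P_0$ that preserve every $H^t$. For $g,h\in P_t$ we have
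\begin{equation}\label{eq:conj}
\delta_t(ghg^{-1})=g\delta_t(h)+(1-ghg^{-1})\delta_t(g),
\end{equation}
and hence $S(w)\le S(w/2)$.

The groups $P_t$ are not known at this stage. However, $N\le G_1$, so the groups $P_t\cap N$ are obtained by $O(\log^2c)$ successive calls for $N$.

\step{Going up}
For $|I|=1$ the groups $\cE(I)$ are vector spaces on which $N$ acts trivially. So $G_1$ for the final list is found by calls of $\Sub(K/N)$, batch by batch. Then $S(2)$ is found by Lemma~\ref{lem:transl}.

Given $S(w/2)$, we compute the groups $G=P_t\cap S(w/2)$ in turn; the last one is $S(w)$. The group $P_t\cap N_\ell$ lies in $G$, since $N_\ell$ acts trivially on every $B_{t'}$ and on $N/N_\ell$. In the affine action defined by $\delta_t$, this group acts by the translations from a submodule $Z$. Let $g\in G$ and $h\in P_t\cap N$. As $g$ preserves $H^t$, we have $\delta_t(ghg^{-1})\equiv g\delta_t(h)\pmod Z$. By \eqref{eq:conj}, the class of $\delta_t(g)$ lies in
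\[
(B_t/Z)^{P_t\cap N}.
\]
The group $G\cap N$ acts trivially on this module, so Lemma~\ref{lem:transl} gives the kernel of $\delta_t$ modulo $Z$. Correcting its generators by the translations from $Z$, and adding the kernel of $\delta_t$ on $P_t\cap N_\ell$, gives $G\cap P_{t+1}$.

\step{Complexity}
The groups $N_a$ and the series of the marks are found by calls for $N$. Each $H_a$ has a series of $O(\log c)$ elementary abelian factors given as explicit spaces, obtained by cutting at the powers of two. Sifting through it yields a presentation and writes any element in the generators. So the spaces $\cD(J)$, the actions on them, and the cocycles $\delta$ are computed by linear algebra.

Choose generators of $H$ adapted to its series. A sequence $(f_a)$ is determined by one value per generator. The first mark has at most $D$ generators, and any other has at most $\log|N|\le2^{\mu+1}$. So the first batch leads to dimension at most $D^2$, and every later batch multiplies the dimension by $2^{O(\mu)}$. There are at most $\log c$ batches.
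\end{proof}

\begin{lemma}\label{lem:pgroup}
If $K$ is a $p$-group, then $\Sub(K)$ in characteristic $p$ takes $(\mu^{\log\mu}\log D)^{O(\log\mu)}$ rounds.
\end{lemma}

\begin{proof}
If the chains of block systems have at most $e\ge2$ steps, apply Lemma~\ref{lem:newton} to the kernel on the middle level. This halves $e$, so the recursion has depth $O(\log\mu)$.

For $e=1$ the group is elementary abelian, and $\Int$ is linear algebra. Apply Lemma~\ref{lem:split} to a filtration with trivial factors. It remains to solve $\Vect$ for vectors $v,v'$, where we may assume that $v$ generates $V$. By commutativity, $(h-1)v\in V_a$ implies $(h-1)V_a\subseteq V_{2a}$. So passing from a solution modulo $V_a$ to a solution modulo $V_{2a}$ is a linear problem.
\end{proof}

\subsection{Nilpotent and semisimple normal subgroups}

\begin{lemma}\label{lem:nilp}
The three problems for $K$ reduce in $(\log D)^{O(1)}$ rounds to the three problems for $(K/\Fit(K))^4$ and to instances of Lemma~\ref{lem:pgroup}. The quantity $\log D$ grows by a factor $\mu^{O(1)}$.
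\end{lemma}

\begin{proof}
Let $N=\Fit(K)$, and let $N_q$ and $N_{q'}$ now denote its Sylow and Hall subgroups.

\step{Intersections}
We describe the computation of $A\cap B$ for subgroups; a coset representative is carried along like a generator. One call for $K/N$ lets us assume $A\le BN$. For all primes $q$ at once, we compute $A_q=A\cap BN_{q'}$, working in $K/N_{q'}$. Take a normal series $N^i$ of $N/N_{q'}$ with at most $\mu$ elementary abelian factors. The group $A\cap BN^i$ acts affinely on the cosets of $BN^{i+1}$ in $BN^i$, and Lemma~\ref{lem:newton} gives the stabilizer $A\cap BN^{i+1}$.

We have $A\cap B=\bigcap_qA_q$, and $A_q$ contains $A\cap N_{q'}$. Intersect the images of the $A_q$ in $K/N$ along a binary tree. Lift each generator to $A$, and correct it by an element of $A\cap N_q$ for each $q$, so that it lies in $A_q$. Finally add the groups $A_q\cap N_q$.

\step{Vectors and subspaces}
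By Lemma~\ref{lem:newton}, applied to $N_p$, we may assume that $N$ is a $p'$-group. The following procedure solves $\Vect$ and then, using $\Vect$ in Lemma~\ref{lem:split}, also $\Sub$. We work over a field $F$, initially $\F_p$, and with a normal series of $N$ with at most $\mu$ abelian factors. Fibers of homomorphisms to $F^*$ are found by pointwise stabilizers, one prime at a time.

Unless $N$ acts by scalars, let $E$ be the image of the last term of the series that does not. The commutators in $E$ are scalars. If the center $Z$ of $E$ is not scalar, put $\mathfrak A=F[Z]$. Otherwise, representatives of different cosets of $Z$ belong to different characters under conjugation by $E$, so they are linearly independent and $|E:Z|\le D^2$. In this case choose a nonscalar $z\in E$, put $\mathfrak A=F[z]$, and branch over the normalizer of $\mathfrak A$.

The algebra $\mathfrak A$ is commutative and semisimple. By Lemma~\ref{lem:split} we pass to one homogeneous component, on which it acts as a field $F'$. We extend scalars to $F'$ and use the lemma again to pass to one eigenspace, whose dimension over $\F_p$ is still at most $D$. A step of the first kind retains $E$ and makes its center scalar. A step of the second kind at least halves the dimension over the current field, because $z$ is conjugate to $\zeta z$ for a scalar $\zeta\ne1$. So after $O(\mu+\log D)$ steps, $N$ acts by scalars.

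Now replace an $F$-subspace $U$ by $\mathrm{Hom}_F(V,U)\subseteq\mathrm{End}_F(V)$, where $K$ acts by conjugation and $N$ acts trivially. For vectors, do this for the lines they span; what remains is a homomorphism to $F^*$.
\end{proof}

\begin{lemma}\label{lem:soc}
Suppose that, in every subgroup $H\le K$, the centralizer of each nonabelian minimal normal subgroup has index $2^{k^{O(1)}}$. Then the three problems for $K$ reduce in $(\log D)^{O(1)}$ rounds to the three problems for groups $H/\Soc(H)$, $H\le K$, in dimension $D^{O(1)}$.
\end{lemma}

\begin{proof}
Write $X=\Soc(K)$ as a product of minimal normal subgroups $Y_i$ of $K$.

For $\Int$, first solve the problem in $K/X$. The pairs $(a,b)$ from the two given cosets that agree modulo $X$ then form a known coset in $K\times K$. Such a pair has $a=b$ exactly if it agrees modulo every $C_K(Y_i)$. This prescribes one value in each of the two-sided actions on the sets $K/C_K(Y_i)$, which can be listed.

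Let $\mathfrak a_i$ be the ideal of $\F_pX$ generated by the elements $y-1$, $y\in Y_i$, and let $\mathfrak a_J=\prod_{i\in J}\mathfrak a_i$. These ideals commute and are idempotent, since the $Y_i$ are perfect. If $\mathfrak a_JV\ne0$, then $\mathfrak a_J$ is nonzero on an $X$-composition factor. Over the algebraic closure this gives a tensor product of $|J|$ nontrivial modules, so $|J|\le\log D$. Hence the submodules
\[
V^t=\{v:\mathfrak a_Jv=0\text{ whenever }|J|=t+1\}
\]
form a filtration of length at most $1+\log D$. The factor $V^t/V^{t-1}$ embeds in the sum, over $|J|=t$, of the modules $W_J=V^t/\{v\in V^t:\mathfrak a_Jv=0\}$. Only the $Y_i$ with $i\in J$ act on $W_J$. After branching over the centralizer of these, the remaining part of $X$ acts trivially on $W_J$.

To solve $\Vect$, go down the filtration. At each factor solve the affine problems in all $W_J$ by this branching and Lemma~\ref{lem:transl}, and intersect the answers. To solve $\Sub$, refine the filtration so that each factor embeds in one $W_J$, and use Lemma~\ref{lem:split}. Its calls of $\Vect$ concern subgroups $H$ and are solved as above, with $H$ in place of $K$.
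\end{proof}

\subsection{Tame groups}

A nonabelian simple group is \emph{small} if it is a section of $\Alt(k)$ or of $\PGL_{\log k}(F)$ for a finite field $F$. Otherwise it is \emph{large}. A tower is \emph{tame} if it has a normal subgroup of Fitting length at most 3 whose quotient embeds in a direct product of groups of order $2^{k^{O(1)}}$ without large composition factors.

\begin{theorem}\label{thm:tame}
For a tame tower and $D=2^{O(\mu)}$, the three problems take $2^{O((\log n)^{9/10})}$ rounds.
\end{theorem}

\begin{proof}
Apply Lemmas \ref{lem:nilp} and \ref{lem:soc} alternately. The hypothesis of the latter holds, because a nonabelian chief factor of a subdirect product comes from one of its projections.

To bound the depth of the recursion, consider a game. In one \emph{move}, an adversary passes to a section, we factor out its Fitting subgroup, the adversary passes to a section again, and we factor out its largest semisimple normal subgroup. Let $h(G)$ be the largest number of moves needed to make $G$ trivial. We have
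\[
h(G)\le h(N)+h(G/N)\ \text{ for }N\lhd G,\qquad h\Bigl(\prod G_i\Bigr)\le\max h(G_i).
\]
The first inequality holds because $\Fit$ and $\Soc$ of a normal subgroup lie in those of the whole group. The second holds because a subdirect product of groups $H_i$ meets $\prod\Fit(H_i)$ in a nilpotent normal subgroup, and $\prod\Soc(H_i)$ in a semisimple one. Also $h(G)\le\log|G|$, and $h(G)\le1$ for nilpotent $G$.

We claim that $h(\Sym(a))=O(\log^2a)$. After the first move, the position is a section of a product of groups $H/\Soc(H)$ with $H$ transitive of degree at most $a$. If $H$ is a giant, this quotient has bounded order. If $H$ is imprimitive, then $h(H)\le h(\Sym(b))+h(\Sym(b'))$ with $b,b'\ge2$ and $bb'\le a$. Otherwise, by (F1), either $\log|H|=O(\log^2a)$, or $H\le\Sym(b)\wr\Sym(j)$ with $b\le2\sqrt a$ and $j\le\log a$. The claim follows by induction.

Similarly $h(\PGL_a(F))=O(a^2)$. Over the algebraic closure, a finite subgroup is reducible, imprimitive, a tensor product, tensor induced, a normalizer of extraspecial type of order $a^{O(\log a)}$, or almost simple \cite{KL}. In the last case the first move leaves derived length at most~3. In the other cases the two inequalities and induction apply. Thus $h(T)=O(\log^2k)$ for small $T$.

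Let $G$ have order at most $2^\lambda$, $\lambda=k^{O(1)}$, and no large composition factors. It has a normal series whose factors are its solvable radical, a semisimple group, a group of derived length at most 3, and a subgroup of $\Sym(\lambda)$. By (F5), $h(G)=O(\log^2k)$. The same bound follows for tame groups and their direct powers.

The recursion therefore has depth $O(\log^2k)$. Throughout it, and within Lemma~\ref{lem:pgroup}, $\log D\le\mu^{O(\log^2k)}=2^{O(\sqrt{\log n})}$. The number of rounds is $\mu^{O(\log^4k)}=2^{O((\log n)^{9/10})}$.
\end{proof}

\section{Groups of small width}\label{s:small}

\begin{theorem}\label{thm:small}
String Isomorphism for groups of degree $n^{O(1)}$ and width at most $m_0$ takes $2^{O((\log n)^{9/10})}$ rounds.
\end{theorem}

The proof occupies this section.

\subsection{The size of an instance}

By the classification, a large group $T$ of width at most $m_0$ is classical of dimension greater than $\log k$. Define
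\[
w(G)=\sum_T\min\bigl(\log|T|_2,\log|T|_3\bigr),
\]
where $T$ runs over the large composition factors of $G$ and $|T|_q$ is the order of a Sylow $q$-subgroup. The function $w$ is additive in extensions and does not increase on sections. The Weyl group shows that $w(T)\ge\varepsilon\log k$ for our large groups $T$, with an absolute constant $0<\varepsilon\le1$.

A primitive group $G$ of degree $b\le n^{O(1)}$ and width at most $m_0$ has $w(G)=O(\log b)$. For affine groups this follows from (F5), since one of the primes 2 and 3 is not the characteristic. Otherwise all large factors lie in the socle $T^j$. By the O'Nan-Scott theorem \cite{DM}, $b$ is at least the $(j/2)$-th power of the least index of a proper subgroup of $T$, and (F4) and (F5) give the bound.

An \emph{instance} consists of a tower $K$, a string $x$, and an invariant partition of the domain into \emph{fibers}, such that all points of a fiber $\omega$ have the same stabilizer $C_\omega$. Thus $C_\omega\lhd K_\omega$. The \emph{size} of $K$ on an orbit meeting $\omega$ is
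\[
|K:K_\omega|\cdot2^{w(K_\omega/C_\omega)}.
\]
The size $\sigma$ of the instance is the maximum over the orbits. Passing to subgroups or to invariant sets does not increase it, and doubling multiplies it by 2.

A stabilizer problem as in the theorem becomes an instance of size $n^{O(1)}$ as follows. Choose a maximal chain of block systems on each orbit. Let $C_\omega$ fix every child of every block that contains the point $\omega$. This subgroup is subnormal in $K$ and normal in $K_\omega$. Replace the orbit of $\omega$ by $K/C_\omega$, with the original points as fibers, and pull the string back. The group $K_\omega/C_\omega$ embeds in a product of primitive groups whose degrees multiply to $n^{O(1)}$, which bounds the size. By (F1), the new degree is $2^{O(m_0\log^3n)}$. It stays below $2^\mu$ under the $O(\log n)$ nested doublings made in this and the previous section.

\subsection{A structure lemma}

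A normal subgroup $R$ of $K$ is \emph{admissible} if it has index at most $2^{k^2}$ and is an intersection of kernels of actions on block systems of orbits. At most $k^2$ kernels are needed, so the admissible subgroups can be listed. Let $W_R$ be the union of the $K$-orbits on which the size of $R$ is at most $k^{-\varepsilon}$ times the size of $K$. Let $L_R$ be the pointwise stabilizer in $K$ of the complement of $W_R$. Let $L$ be the product of all the normal subgroups $L_R$.

\begin{lemma}\label{lem:structure}
Modulo its Fitting subgroup, $K/L$ embeds in a direct product of groups of order $2^{k^{O(1)}}$ without large composition factors.
\end{lemma}

\begin{proof}
The Fitting subgroup is the intersection of the centralizers of the chief factors. So let $M$ be a chief factor of $K/L$, and let bars denote images in $K/C_K(M)$. We must bound $\bar K$.

Call an orbit $\Delta$ \emph{relevant} if $K^\Delta$ has a chief factor that is $K$-isomorphic to $M$. Relevant orbits exist, and $\bar K$ is a quotient of $K^\Delta$ for each of them. No normal subgroup $R$ of index at most $2^{k^2}$ can reduce the size by the factor $k^\varepsilon$ on all relevant orbits. Otherwise, enlarge $R$ to the kernel of the action on its orbits inside the relevant $K$-orbits. This makes it admissible and does not change those sizes. Then $K/L_R$ has no chief factor $K$-isomorphic to $M$, which is absurd.

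Put $\kappa=2k\mu^2$. We construct such an $R$ in each of the following cases, which are therefore impossible.
\begin{enumerate}
\item[(i)] $M$ is nonabelian and has more than $\kappa$ simple factors.
\item[(ii)] $M$ is abelian, and $\bar K$ has an elementary abelian normal subgroup $A$ of rank greater than $\kappa$.
\item[(iii)] $M$ is a product of at most $\kappa$ large simple groups.
\end{enumerate}
Below, $\omega$ is a fiber meeting a relevant orbit, and $C=C_\omega$.

If $M$ is nonabelian, let $\Theta$ be the set of its simple factors, and let $Z$ consist of those not contained in $\bar C$. Since $\bar C\cap M$ is a product of factors, $|Z|\le\mu$. Also $Z\ne\emptyset$. Otherwise take a minimal subnormal subgroup $Y$ of $K$ that maps onto a factor $T$. Consider a subnormal series from $K$ to any conjugate of $C$. If $Y$ lies in one term and $K'$ is the next, then $[Y,K']\le Y\cap K'$ still maps onto $T$, so $Y\le K'$. Thus $Y$ acts trivially on the orbit, a contradiction.

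In case (ii), $|A|$ is prime to $|M|$. Let $\Theta$ be the set of kernels of the irreducible $A$-submodules of $M$. They are conjugate, at most $2^\mu$ in number, and have trivial intersection. Let $Z$ consist of those that contain $A\cap\bar C$. This set is nonempty by Lemma~\ref{lem:fixed}, and $|A:A\cap\bar C|\le2^\mu$. If $|Z|>|\Theta|/k$, then some $k\mu+1$ translates of $Z$ cover $\Theta$, and the rank of $A$ is at most $\mu(k\mu+1)\le\kappa$. Hence $|Z|\le|\Theta|/k$.

In cases (i) and (ii) we thus have a transitive $K$-set $\Theta$, independent of $\omega$, and a nonempty $K_\omega$-invariant subset $Z$ of density at most $1/k$. The group induced on $Z$ has order at most $2^{\mu^2}$; in case (ii), this is because the action factors through $\Aut(A/(A\cap\bar C))$. The pointwise stabilizer $C_0$ of $Z$ in $C$ is subnormal in $K$ and has index at most $2^{\mu+\mu^2}$.

Let $B$ be the largest subnormal subgroup of $K$ that fixes a given point of $\Theta$. It exists by Wielandt's join theorem. Its index is $2^{\mu^{O(1)}}$, by the construction of the groups $C_\omega$ applied to $\Theta$. The group $C_0$ fixes every point of $K/B$ that lies above $Z$. Take a chain of block systems on $K/B$ with regular steps. Let $\Theta'$ be its last level on which $K$ induces a group of order at most $2^{k^2}$, and let $R$ be the kernel on $\Theta'$.

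The blocks of $\Theta'$ that contain a point above $Z$ have density at most $1/k$. This is clear if $\Theta'=K/B$. Otherwise, if the density were larger, $k\mu^{O(1)}$ translates would cover $\Theta'$. The intersection of the corresponding conjugates of $C_0$ would fix a child of every block, and so act trivially on the next level. Its index is at most $2^{k^2}$, contrary to the choice of $\Theta'$. As $K_\omega R$ preserves a nonempty set of density at most $1/k$, we get $|K:K_\omega R|\ge k$, as required.

In case (iii) take $R=C_K(M)$, which has index at most $2^{k^2}$, and a factor $T\in Z$. If $T\not\le\bar K_\omega$, then $|K:K_\omega R|\ge|T:T\cap\bar K_\omega|>k$. Otherwise $T$ is a composition factor of $\bar K_\omega/\bar C$, so passing to $R$ lowers $w(K_\omega/C)$ by at least $\varepsilon\log k$.

So all nonabelian chief factors of $K/L$ have at most $\kappa$ simple factors, and these are small. This bounds $\bar K$ for nonabelian $M$. Let $M$ be abelian. As a quotient of a transitive tower, $\bar K$ has at most $\mu$ nonabelian chief factors and at most $\mu$ prime divisors, and its elements of prime power order have order at most $2^\mu$.

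Let $Q$ be a Thompson critical subgroup of a Sylow subgroup of $\Fit(\bar K)$. It is characteristic and self-centralizing in that Sylow subgroup, and has class at most 2. Since (ii) fails, its center has order at most $2^{\mu\kappa}$. Hence at most $\mu\kappa$ absolutely irreducible $Q$-constituents of $M$ together form a faithful module. Each has degree at most $2^\mu$, so the image of $Q$ in it has a center of index at most $2^{2\mu}$. Therefore $\log|Q|=k^{O(1)}$. A group with a self-centralizing normal subgroup of order $2^b$ has order at most $2^{b^2+b}$. Apply this first to the Sylow subgroups of $\Fit(\bar K)$, and then to $\bar K$ and its generalized Fitting subgroup. We obtain $\log|\bar K|=k^{O(1)}$.
\end{proof}

For a set $\pi$ of primes, a \emph{$\pi$-orbit} is an orbit whose length is divisible by exactly one prime of $\pi$. The primes dividing $|\Delta|$ are those dividing $|K^\Delta|$. Let $\Pi$ be the family of residue classes of primes to moduli at most $\mu^3$. For each orbit $\Delta$ and each prime $p$ dividing its length, some $\pi\in\Pi$ contains $p$ and makes $\Delta$ a $\pi$-orbit. Indeed, the differences between $p$ and the other prime divisors have at most $\mu^2$ prime factors in total.

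\begin{lemma}\label{lem:impose}
Suppose that all orbits of $K$ are $\pi$-orbits. Let $H$ be the common kernel of given cocycles of dimension $2^{O(\mu)}$, one in each characteristic from $\pi$. If each index $|L_R:H\cap L_R|$ involves only primes from $\pi$, then $H$ can be computed in $2^{O((\log n)^{9/10})}$ rounds.
\end{lemma}

\begin{proof}
For $q\notin\pi$, a Sylow $q$-subgroup of $H\cap L$ meets each $L_R$ in a Sylow subgroup of $L_R$. It is therefore a Sylow subgroup of their product $L$. So $|L:H\cap L|$ involves only primes from $\pi$.

Sylow subgroups of $L$ for different primes of $\pi$ move disjoint sets of orbits. Their product $P$ is thus a nilpotent Hall subgroup, and $L=P(H\cap L)$. By the Frattini argument, we can multiply each generator of $K$ by an element of $L$ so that it normalizes $P$. The new generators generate a group $U$ with $UL=K$.

Repeat this for each $\pi'\in\Pi$ in turn, with $U$ and $U\cap L$ in place of $K$ and $L$, working on the $\pi'$-orbits of $K$. At the end $U$ still normalizes $P$, and still $UL=K$. On every $K$-orbit all Sylow subgroups of $U\cap L$ are now normal, so $U\cap L$ is nilpotent. By Lemma~\ref{lem:structure}, $UP$ is tame, and Theorem~\ref{thm:tame} gives $H\cap UP$. Since $K=UP(H\cap L)$, we have $H=(H\cap UP)(H\cap L)$.

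It remains to generate $H\cap L$. Fixing blocks one at a time, from the top, gives a subnormal series $L=L^0\rhd L^1\rhd\cdots$ with indices at most $2^\mu$. By subnormality, $L^i=(P\cap L^i)(H\cap L^i)$. For all $i$ and all coset representatives $g$ of $L^{i+1}$ in $L^i$ at once, use Theorem~\ref{thm:tame} to find $y\in P\cap L^i$ with $y^{-1}g\in H$. Let $H'$ be generated by $H\cap P$ and these elements $y^{-1}g$. Downward induction gives $L^i=(P\cap L^i)(H'\cap L^i)$. Hence $L=PH'$, and $H'=H\cap L$.
\end{proof}

\subsection{The algorithm}

We compute the stabilizer $S$ of $x$ in an instance of size $\sigma$, using recursive calls of size at most $2\sigma/k^\varepsilon$. By branching over $R$ and doubling, one round gives the stabilizer of $x|_{W_R}$ for every admissible $R$.

One round also gives the stabilizer $S_\Delta$ of $x|_\Delta$ for every orbit $\Delta$. If $\Delta$ meets fewer than $k$ fibers, list $K^\Delta$. Otherwise take a maximal chain of block systems on these fibers, and branch over the kernel on its first level with at least $k$ blocks. This kernel has index at most $k!\,2^{\mu k}$.

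The algorithm makes \emph{passes}, which shrink $K$ and refine $x$ without changing $S$. It stops when $x$ is constant on all orbits, for then $K=S$.

A pass begins by computing the groups $S_\Delta$ and recoloring each $\Delta$ by the orbits of $S_\Delta$. The orbits on which $x$ is not constant are declared \emph{active}. Let $A_\ell$ be the kernel of $K$ on all block systems of orbits that have subnormal stabilizers and fewer than $2^\ell$ blocks. Then $A_1=K$ and $A_{\mu+1}=1$. Each $A_\ell/A_{\ell+1}$ is a direct product of simple groups, because a system with fewer than $2^{\ell+1}$ blocks is at most one step below a system with fewer than $2^\ell$. Insert one more kernel between $A_\ell$ and $A_{\ell+1}$ to separate an abelian factor from a semisimple one.

We go down this series with a subgroup $G$, initially $K$. Before a factor $A/A'$ is treated, we have
\begin{equation}\label{eq:inv}
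SA\le G,\qquad G\le S_\Delta A\quad\text{for all active }\Delta,
\end{equation}
and afterwards the same holds with $A'$. Let $\nu$ denote the product of the orders of the nonabelian composition factors of a group. An orbit $\Delta$ is deactivated only for one of three reasons.
\begin{enumerate}
\item[(a)] $G$ is intransitive on $\Delta$. We test this whenever $G$ changes.
\item[(b)] We have found an $S$-invariant nonconstant coloring of the set $\Delta/A$ of $A$-orbits.
\item[(c)] $\nu((G\cap A)^\Delta)<\nu(A^\Delta)$.
\end{enumerate}
At the end of the pass, $K$ is replaced by $G$, and $x$ is refined by the colorings from (b).

\step{An abelian factor}
For active $\Delta$, write $g\in G$ as $g=as$ with $a\in A$ and $s\in S_\Delta$. The class of $a$ in $M_\Delta=A/(S_\Delta\cap A)A'$ defines a cocycle with kernel $G\cap S_\Delta A'$. The module $M_\Delta$ is a quotient of $A^\Delta/A'^\Delta$, on which $A$ acts trivially. By Lemma~\ref{lem:fixed}, the composition factors of its $p$-part therefore occur in $\F_p^{\Delta/A}$.

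We treat the sets $\pi\in\Pi$ in turn. For each, restrict $G$ to the active $\pi$-orbits, and consider the $\pi$-parts of their cocycles. For every admissible subgroup $R$ of the restricted group, compute the stabilizer $S_R$ of $x|_{W_R}$. If some $S_R$ is intransitive on $\Delta/A$, deactivate $\Delta$ for reason (b).

Let $H$ be the common kernel of the cocycles that remain. For fixed $R$ and $p$, the common kernel of those in characteristic $p$ with $\Delta\subseteq W_R$ contains $S_R$. By Lemma~\ref{lem:index} its index is a power of $p$. The cocycles of the orbits outside $W_R$ vanish on $L_R$. Since $L_R$ is normal, $|L_R:H\cap L_R|$ involves only primes from $\pi$. Lemma~\ref{lem:impose} now computes $H$, and we replace $G$ by its preimage.

\step{A semisimple factor}
Write $X=A/A'$ as a product of minimal normal subgroups $Y$ of $G/A'$. For active $\Delta$, the image $H_\Delta$ of $G\cap S_\Delta$ satisfies $H_\Delta X=G/A'$. If $H_\Delta$ contains $X$, then \eqref{eq:inv} already holds for $\Delta$ with $A'$. Otherwise, by (F3), either $H_\Delta\cap X$ has a proper projection to some $Y$, or its projection to some $Y\times Y'$ is the graph of an isomorphism. Multiply $H_\Delta$ by all the other minimal normal subgroups in $X$, and call the result a \emph{constraint} on $Y$ or on $\{Y,Y'\}$.

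Form a graph whose vertices are the groups $Y$ and a root. A constraint on $Y$ is an edge from $Y$ to the root, and a constraint on $\{Y,Y'\}$ is an edge between $Y$ and $Y'$. Choose a spanning forest, and replace $G$ by the preimage of the intersection of its constraints.

This intersection is elementary to compute. Every generator can be corrected by an element of $X$ so as to satisfy all constraints of the forest: choose the components at the neighbors of the root and at one vertex of each other tree, and propagate along the isomorphisms. The intersection with $X$ is found in the same way. For every constraint, whether in the forest or not, the new $(G\cap A)/A'$ has a proper projection to the corresponding $Y$ or $Y\times Y'$. These factors are sections of $A^\Delta$, because $S_\Delta$ contains the kernel on $\Delta$. So all orbits that gave a constraint can be deactivated for reason (c).

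\begin{lemma}\label{lem:passes}
There are $O(\mu^4)$ passes.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tower}.1, the orbit of a point splits at most $\mu$ times. We bound the number of passes during which a set $\Delta$, with $x$ not constant on it, remains an orbit. In each of them $\Delta$ is deactivated for reason (b) or (c), since otherwise the final $G$ lies in the intransitive group $S_\Delta$.

In case (b), $S_\Delta$ is transitive on $\Delta/A$ by \eqref{eq:inv}. So the new coloring splits every orbit of $S_\Delta$. This can happen at most $\mu$ times.

For case (c), fix a chain of block systems on $\Delta$ with regular simple steps. It remains such a chain for all transitive subgroups. For a step with nonabelian group $T$ and for an index $\ell$, consider the elements of $A_\ell$ that fix all parent blocks. By normality and (F3), they induce a group $T^j$ on the children. Here $j$ is zero or the number of classes of an invariant partition of the parents. The group $A_\ell$ only decreases from pass to pass, so a change of $j$ at least halves it. The product of the numbers $|T|^j$ over the steps is $\nu(A_\ell^\Delta)$. Hence case (c) changes one of at most $\mu^2$ numbers $j\le2^\mu$, which can happen $O(\mu^3)$ times.
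\end{proof}

Thus an instance needs $\mu^{O(1)}$ rounds of recursive calls and of calls of Lemma~\ref{lem:impose}. The recursion has depth $O(\log n/\log k)$, and $\mu^{O(\log n/\log k)}=2^{O((\log n)^{9/10})}$. This proves Theorem~\ref{thm:small}.

\section{Arbitrary groups}\label{s:giants}

\begin{theorem}\label{thm:main}
String Isomorphism for permutation groups of degree $n$ can be solved in deterministic space $2^{O((\log n)^{9/10}\log\log n)}$, and by uniform circuits of bounded fan-in whose depth obeys the same bound.
\end{theorem}

Let $K\le\Sym(\Omega)$ have degree $n^{O(1)}$, orbits of length at most $\sigma$, and width $m>m_0$. Let $S$ be the stabilizer of the string $x$. We make recursive calls of two types; the bounds include doubling.
\begin{description}
\item[(A)] The width is at most $m$, the orbits have length at most $\sigma/\sqrt m$, and the degree is at most $2|\Omega|$.
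\item[(B)] The width is at most $m/r$, and the degree is at most $2m^4$.
\end{description}
The theorem will follow from the next lemma.

\begin{lemma}\label{lem:phase}
In $(\log n)^{O(1)}$ rounds of such calls we can find $Y\le S$ and a subgroup $K'\le K$ of width at most $0.99m$ such that $S=Y(S\cap K')$.
\end{lemma}

\subsection{The large alternating factors}

Choose a maximal chain of block systems on each orbit, and let $K^{(i)}$ be the kernel on level $i$. By (F1) and (F3), $K^{(i)}/K^{(i+1)}$ has a normal subgroup $\prod_{\theta\in\Theta_i}\Alt(\Gamma_\theta)$, with $m/2<|\Gamma_\theta|\le m$, whose quotient has width at most $m/2$. The group $K$ acts by conjugation on the set $\Theta=\bigcup\Theta_i$ of \emph{factors} and on the disjoint union $\Gamma$ of the sets $\Gamma_\theta$. Its orbits on $\Theta$ have length at most $2\sigma/m$.

Consider a natural set with more than $m/2$ points, belonging to the Cameron group at some block. It embeds in some $\Gamma_\theta$, equivariantly under its stabilizer $K_0$. To see this, take the last $i$ for which $K_0\cap K^{(i)}$ acts nontrivially on the set, and hence as a giant. As $K_0$ has index $n^{O(1)}$, (F2) shows that the image of this group modulo $K^{(i+1)}$ has a normal subgroup $\prod\Alt(\Gamma_\theta\setminus E_\theta)$, with $|E_\theta|=O(\log n)$ and with quotient of width at most $m/2$. Exactly one of these alternating groups acts on the natural set, and it identifies the set with $\Gamma_\theta\setminus E_\theta$. The embedding is found by comparing point stabilizers.

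A point $\omega\in\Omega$ selects a subset of each natural set along its chain of blocks. Through the embeddings, it thus has a \emph{support} of at most $\log\sigma$ points of $\Gamma$.

We also need a tree on which $K$ acts and whose leaves map onto $\Omega$. At the root we choose an orbit. At a block with a Cameron group, we choose an ordering of the natural sets from a fixed $K$-orbit of orderings, and then choose the points of the subsets one at a time. At any other block, we choose an ordering of its children from a fixed $K$-orbit of orderings and go to the first child. This tree has depth $O(\log n)$ and size $n^{O(\log n)}$. Its inner nodes are of two kinds. At a \emph{rigid} node, an element that fixes one child fixes all, so each child determines an ordering of the children, equivariantly. A \emph{free} node has at most $m$ children. If it has more than $m/2$, they are points of one set $\Gamma_\theta$, and each lies in the support of every leaf below it.

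\begin{lemma}\label{lem:mark}
Suppose that each $\Gamma_\theta$ carries a structure and that all isomorphisms between these structures are known. The stabilizer of this family in $K$, and the transporter between two such families, can be found in $O(\log n)$ rounds of calls of type (A).
\end{lemma}

\begin{proof}
Treat $\Theta_0,\Theta_1,\dots$ in turn. Before $\Theta_i$, the current group contains $K^{(i)}$. An \emph{orientation} of $\Gamma_\theta$ is an ordering up to even permutations. Color each oriented set $\Gamma_\theta$, $\theta\in\Theta_i$, by the isomorphism type of its oriented structure. This string problem is of type (A). Every solution can be corrected by an element of $K^{(i)}$ that induces suitable even permutations. Correct the representative and the generators. Then add the kernel of $K^{(i)}$ on these sets and preimages of the even automorphisms of the structures.
\end{proof}

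\subsection{Flaws and markings}

From now on a \emph{graph} is a complete digraph with colored vertices and arcs. Subsets and ordinary digraphs are special cases.

\begin{lemma}\label{lem:graphs}
The following can be computed with calls of type (B).
\begin{enumerate}
\item[\bf 1.] The isomorphisms between two graphs on at most $m$ vertices, in $O(\log n)$ rounds.
\item[\bf 2.] The transporter between two colorings of $j$-tuples, under a group of degree at most $m$ and width at most $m/r$, in $O(j)$ rounds.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} Put $s=m/(2r)$. Given some individualized vertices, classify all vertices by their colors and by the colors of their arcs to and from these. Suppose that for some vertex $z$ and some class, every pair of arc colors between $z$ and the class misses more than $s$ vertices of the class. Then individualize $z$. This separates at least $s^2/2$ pairs, so it happens $O(r^2)$ times. We try all images of the chosen vertices in the other graph.

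Now every vertex has a dominant pair of colors toward each class of size greater than $2s$. Refine the classes by this information. Between two refined classes of size greater than $2s$, the dominant colors seen from the two sides agree. Delete all dominant arcs at refined classes of size greater than $2s$. In the remaining graph, each vertex has at most $m/r$ neighbors in each class. As in \cite{Luks82}, the automorphism group of any rooted ball then has width at most $m/r$.

We compute the isomorphisms between all rooted balls of radius $1,2,4,\dots$. Radius 1 is a string problem on pairs. To double the radius, first keep the isomorphisms of the balls that preserve the types of the balls around their vertices. These and the known isomorphisms form a coset acting on the pairs $(u,v)$, where $u$ is in the ball and $v$ is in the ball around $u$. Require it to preserve equality and colors of the second coordinates. This is a string problem on at most $m^4$ points. In the end we know the isomorphisms between all connected components, and hence between the graphs.

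{\bf 2.} Let $c,c'$ be the colorings. By induction we know, for all $\gamma,\gamma'$, the coset $C(\gamma,\gamma')$ taking $c(\gamma,\cdot)$ to $c'(\gamma',\cdot)$. One string problem finds the $g$ with $C(\gamma,g\gamma)\ne\emptyset$ for all $\gamma$. The maps $(\gamma,u,v)\mapsto(g\gamma,h_\gamma u,gv)$ with $h_\gamma\in C(\gamma,g\gamma)$ form a coset. Require it to preserve the set of triples with $u=v$.
\end{proof}

A factor $\theta$ is \emph{wide} if $|\Gamma_\theta|>0.9m$. A set of vertices of a graph is \emph{homogeneous} if its vertices have one color and its arcs have one color. A \emph{flaw} at a wide factor $\theta$ is a graph on $\Gamma_\theta$ with no homogeneous set of more than $0.9m$ vertices. There are two kinds of \emph{basic} flaws. One is a subset such that both it and its complement have at most $0.9m$ points. The other is a regular digraph of degree between 1 and $m/2$ on a marked set of more than $0.9m$ points. The latter is a flaw because a regular digraph that is neither empty nor complete has no homogeneous set containing more than half of its vertices.

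All families constructed below are \emph{invariant}: an element $g\in S$ takes the family at $\theta$ to the family at $g\theta$. To ensure this, we treat all factors at once, give common names to isomorphism types, and always keep all objects that a construction produces.

\begin{lemma}\label{lem:design}
Let $\theta$ be wide and $2\le j=O(\log n)$. From a graph on $\Gamma_\theta$, or from a coloring of its $j$-tuples of distinct points, we can obtain in $O(\log^2n)$ rounds one of the following: a nonempty family of basic flaws, or a set $D$ of more than $0.9m$ points that is homogeneous, respectively has all its $j$-tuples of one color.
\end{lemma}

\begin{proof}
For a graph, compute the automorphism group. If it acts as a giant on an orbit of more than $0.9m$ points, this orbit is $D$. Otherwise, by (F4), the stabilizer of some set of at most four points has no such long orbit, or is not 2-transitive on it. In the first case one orbit, or an initial union of orbits ordered by their types, is a basic flaw. In the second case some orbit on pairs is one.

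For $j>2$, each $(j-2)$-tuple $\bar a$ defines a graph, in which the points of $\bar a$ get individual colors. If these graphs give no flaws, we get sets $D(\bar a)$. Color $\bar a\gamma$ by the arc color of $D(\bar a)$ if $\gamma\in D(\bar a)$, and by $\bot$ otherwise. Apply induction to this coloring. If it yields a set $D$, the constant color is not $\bot$, since $D$ meets each $D(\bar a)$. So the original coloring is constant on $D$.
\end{proof}

A \emph{marking} of $\theta$ is a structure on $\Gamma_\theta$ whose automorphism group has width at most $0.99m$.

\begin{lemma}\label{lem:marking}
Suppose that some factors carry nonempty invariant families of $2^{(\log n)^{O(1)}}$ flaws. In $(\log n)^{O(1)}$ rounds we can compute invariant markings of these factors and all isomorphisms between them.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:design}, we may assume that the flaws are basic. Replace each digraph of degree at least $m/r^2$ by all those unions of at most $r^2$ out-neighborhoods that have between $0.1m$ and $0.9m$ points. A greedy choice shows that such unions exist. If the family now contains subsets, keep only these. Otherwise keep the digraphs of least degree $s<m/r^2$. The family has at most $2^{r^3}$ members.

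Color each pair of points by the number of subsets that separate it, or by the number of digraphs that contain it as an arc. If this graph is a marking, we use it, with Lemma~\ref{lem:graphs}.1. Otherwise, by (F1), its automorphism group is a giant on an orbit $D$ of more than $0.99m$ points. The marking is then $D$ together with the multiset of restrictions of the members to $D$. If the automorphism group of this structure had width greater than $0.99m$, then by (F2) a member would have a homogeneous set of more than $0.9m$ points. It remains to compute isomorphisms. Note that all pairs in $D$ have the same color.

In the case of subsets, each member divides $D$ into two parts of at least $0.09m$ points. So a random member separates any given pair of $D$ with probability at least $0.01$, and some $O(\log m)$ members separate all points of $D$. We try all their images.

In the case of digraphs, each member has at least $0.88ms$ arcs in $D$. So a given pair of $D$ is an arc of a random member with probability at least $0.88s/m$. Take a subset of at most half of $D$ and a vertex in it. The expected number of arcs from this vertex to the rest of $D$ is at least $0.4s$, so there is such an arc with probability at least $0.4$. Hence the union of some $O(\log m)$ members is connected on $D$, and its degree is at most $m/r$.

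Try all images of these members and of one vertex. For each choice, Lemma~\ref{lem:graphs}.1 confines the isomorphisms on $D$ to a coset of a group of width at most $m/r$. Two multisets of $Q$ digraphs are equal if every set of at most $1+\log Q$ arcs lies in equally many members of each. Indeed, a nonzero function on a Boolean cube that is orthogonal to all monomials of degree at most $j$ has at least $2^{j+1}$ nonzero values. Here $\log Q=(\log n)^{O(1)}$, so Lemma~\ref{lem:graphs}.2 finishes the computation.
\end{proof}

\subsection{Links and local certificates}

A \emph{link} from $\theta$ to $\theta'$ is a partial injection $\Gamma_\theta\to\Gamma_{\theta'}$ defined on more than $0.9m$ points. We maintain invariant families of links and flaws, starting with the identity links and no flaws. A new link is always added together with its inverse. The links divide the wide factors into connected \emph{components}. A factor is \emph{flawed} if it has a flaw. Four observations will be used.
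\begin{description}
\item[(L1)] A flaw pulls back along a link, the points outside the domain getting a new color.
\item[(L2)] The composition of two links is a link, or else its domain is a flaw.
\item[(L3)] Two links $\phi,\psi$ from $\theta$ to $\theta'$ agree on more than $0.9m$ points, or else the digraph of $\psi^{-1}\phi$ is a flaw.
\item[(L4)] If the links in a family pairwise agree on more than $0.9m$ points, then the pairs that belong to more than half of them form a link, or else their domain is a flaw.
\end{description}
In (L2) the domain has more than $0.8m$ points, and averaging shows the same in (L4). In (L3), a set of more than $0.9m$ points contains both ends of some arc. If the set is homogeneous, this arc is a loop, and so all points of the set are fixed.

\begin{lemma}\label{lem:connect}
In $O(\log n)$ rounds we can ensure that in each component either all factors are flawed, or none is and there is exactly one link $\phi_{\theta\theta'}$ for each ordered pair, with $\phi_{\theta\theta}$ the identity.
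\end{lemma}

\begin{proof}
In one round, each unflawed $\theta$ pulls back the flaws of the factors to which it has links. If there are none, it adds all compositions of two links that start at $\theta$. It then replaces its links to each other factor by their majority. By (L2)--(L4), this succeeds or produces flaws at $\theta$. After $i$ rounds, an unflawed factor has a link to every factor that was within distance $2^i$.
\end{proof}

Fix $t=\Theta(\log n)$ large enough for (F6). A factor $\theta$ is \emph{certified} if we have a set $D\subseteq\Gamma_\theta$ of more than $0.9m$ points and, for each $t$-subset of $D$, a subgroup of $S$ that preserves this subset and acts on it as a giant.

\begin{lemma}\label{lem:cert}
In the situation of Lemma~\ref{lem:connect}, $(\log n)^{O(1)}$ rounds suffice to do one of the following, invariantly, for each unflawed wide factor $\theta$: find flaws at $\theta$, find links from $\theta$ to other components, or certify $\theta$.
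\end{lemma}

\begin{proof}
For a tuple $\tau$ of $t$ distinct points of $\Gamma_\theta$, give the \emph{label} $i$ to all points $\phi_{\theta\theta'}(\tau_i)$, and distinguish the factor $\theta$. Let $W_\tau\subseteq\Omega$ consist of the points whose supports contain a labeled point. Each $\Gamma_{\theta'}$ has at most $t$ labeled points. So $W_\tau$ contains at most a fraction $2t\log\sigma/m$ of each $K$-orbit.

Let $H(\tau,\tau')$ consist of the $g\in K$ that take the labels of $\tau$ to those of $\tau'$, and $x|_{W_\tau}$ to $x|_{W_{\tau'}}$. It is computed by Lemma~\ref{lem:mark} and one more call of type (A). Color the pairs $(\tau,\omega)$, giving the same color to $(\tau,\omega)$ and $(\tau',\omega')$ exactly if some element of $H(\tau,\tau')$ takes $\omega$ to $\omega'$. This coloring $c$ is $S$-invariant.

Going up the tree level by level, we assign to each node $v$ a set $D(v)\subseteq\Gamma_\theta$ of more than $0.9m$ points. If flaws or links to other components appear at some level, we keep them all and stop. For a leaf above $\omega$, apply Lemma~\ref{lem:design} to the coloring $\tau\mapsto c(\tau,\omega)$.

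At a rigid node, let $D(v)$ be the intersection of the sets of the children. If it is too small, then in each of the orderings of the children, the first partial intersection with at most $0.9m$ points is a flaw.

At a free node, put $E(u)=\Gamma_\theta\setminus D(u)$ for each child $u$, so $|E(u)|<0.1m$. Color a $t$-tuple by listing, for each of its prefixes, the number of children $u$ for which $E(u)$ contains the prefix. Lemma~\ref{lem:design} gives flaws or a set $D$ on which this coloring is constant. At most $m$ sets $E(u)$ cannot cover all $t$-subsets of $D$, since $9^t>m$. So they cover none. Let $s<t$ be the largest size of an intersection $E(u)\cap D$. Then every $s$-subset of $D$ is such an intersection, which forces $s\le1$.

If $s=0$, put $D(v)=D$. If $s=1$, each point of $D$ lies in exactly one $E(u)$, because $2|D|>m$. This defines an injection of $D$ into the children, that is, a link to some factor $\theta'$. If $\theta'$ is in another component, we stop. Otherwise (L3) gives a flaw, or the link agrees with $\phi_{\theta\theta'}$ on more than $0.9m$ points. Let $D(v)$ be the set of these points.

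Suppose that we reach the root, with a set $D$. Let $\tau$ be a tuple in $D$, and let $\omega\notin W_\tau$. Follow the path to a leaf above $\omega$. For a node $v$ with child $u$ on this path, $D(v)\setminus D(u)$ is empty or consists of a point that is linked to a point of the support of $\omega$. Such a point is not in $\tau$. So $\tau$ lies in the set of the leaf, and $c(\tau,\omega)$ does not depend on the ordering of $\tau$.

Let $H$ be the union of the sets $H(\tau,\tau')$ over all reorderings $\tau'$ of $\tau$. We have shown that, in this group, the stabilizer of each point outside $W_\tau$ maps onto $\Sym(t)$. By (F6), the pointwise stabilizer of $\Omega\setminus W_\tau$ in $H$ maps onto a giant. It preserves $x$ both on $W_\tau$ and outside it. So $\theta$ is certified.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Apply Lemmas \ref{lem:cert} and \ref{lem:connect} alternately. A component without flawed or certified factors acquires one or merges with another component. So after $O(\log n)$ repetitions, every wide factor is flawed or has a link to a certified factor. The families of flaws have size $2^{(\log n)^{O(1)}}$, since a round of pulling back multiplies it by at most this much.

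Factors that are not wide get the empty marking. Flawed factors get their markings from Lemma~\ref{lem:marking}. For the others, let $Y$ be generated by all the certifying subgroups. By invariance, $Y\lhd S$. Take a Sylow 2-subgroup $P$ of $Y$, so that $S=YN_S(P)$. Let $Q$ be the group induced by $P_\theta$ on $\Gamma_\theta$. We mark $\theta$ by the partition of $\Gamma_\theta$ into the orbits of the Frattini subgroup $\Phi(Q)$, regarded as an equivalence relation.

We check that this is a marking. Let $\theta$ be linked to a factor $\theta'$ that is certified with the set $D$. All 6-tuples of distinct points of $D$ lie in one orbit of $Y_{\theta'}$. A regular digraph with a clique on more than half of its vertices is complete. Applying this repeatedly, we see that $Y_{\theta'}$ is 6-transitive, hence a giant, on the orbit containing $D$.

The subgroup $Y_\theta\cap Y_{\theta'}$ has index at most $|\Theta|$ in $Y_{\theta'}$ and preserves the link, whose range misses fewer than $0.1m$ points. So the order of the group induced by $Y_\theta$ on $\Gamma_\theta$ has 2-part at least $2^{0.8m-O(\log n)}$. As $|P:P_\theta|\le|\Theta|$, also $|Q|\ge2^{0.8m-O(\log n)}$.

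Let $\Phi(Q)$ have $f$ fixed points. The group $Q$ is elementary abelian on them, so $|Q|\le2^{f/2}2^{m-f}$, and $f\le m/2$. All orbits of $\Phi(Q)$ have length at most $m/2$. Hence the automorphism group of the partition has width at most $m/2$.

Let $K'$ be the stabilizer of all markings, computed by Lemma~\ref{lem:mark}. Intersecting it with the series $K^{(i)}$ shows that its width is at most $0.99m$. It contains $N_S(P)$, so $S=Y(S\cap K')$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After doubling we have a stabilizer problem. Apply Lemma~\ref{lem:phase} $O(\log n)$ times, until the width is at most $m_0$, and finish with Theorem~\ref{thm:small}. This takes $(\log n)^{O(1)}$ rounds of recursive calls.

Consider a chain of nested calls. The widths at which they are made do not increase, and they exceed $m_0$. So there are $O(\log n/\log r)$ calls of type (B), and $O(\log n/\log r)$ calls of type (A) before the first of them. Suppose that a call of type (B) is made at width $m$, and that the next such call, or the last call of the chain, is made at width $m'$. The number of calls of type (A) in this stretch is at most
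\[
\frac{10\log m}{\log m'}\le10+\frac{10(\log m-\log m')}{\log r}.
\]
The sum telescopes, so the chain has length $O(\log n/\log r)=O((\log n)^{9/10})$. In particular, all degrees remain $n^{O(1)}$.

The total number of rounds is $(\log n)^{O((\log n)^{9/10})}$ times the bound of Theorem~\ref{thm:small}. So the parallel time is bounded by \eqref{eq:main}. Simulating the parallel machine in sequential space, and that by circuits, costs only a polynomial \cite{FW,Borodin}.
\end{proof}

A graph is a string on pairs of vertices, under the action of the symmetric group. This gives the result announced in the introduction.

\begin{corollary}
Isomorphism of $n$-vertex graphs can be decided, and an isomorphism and generators of the automorphism group can be found, in deterministic space $2^{O((\log n)^{9/10}\log\log n)}$.
\end{corollary}

Together with the \textsf{P}-completeness results of \cite{Grohe,KV}, it yields the following.

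\begin{corollary}
Suppose that Graph Isomorphism is \textsf{P}-hard under logspace reductions, as it would be if equivalence under color refinement or the existence of a common cover reduced to it. Then $\textsf{P}\subseteq\textsf{DSPACE}(n^{o(1)})$.
\end{corollary}

\section{Comments and questions}\label{s:open}

\que
We did not optimize the exponent $9/10$. Can Graph Isomorphism be solved in polylogarithmic space? Each of the three parts of our proof loses more than a polylogarithmic factor. The smallest such loss is in Lemma~\ref{lem:pgroup}, which seems the natural place to start.

\que
Our circuits have size $\exp(n^{o(1)})$. Can depth $n^{o(1)}$ and quasipolynomial size be achieved together? For graphs of bounded degree, one may ask for depth $n^{o(1)}$ and polynomial size.

\que
The algorithm often gives arbitrary names to invariant sets. This is harmless for stabilizers, but it does not give a canonical form. Can graphs be canonized in space $n^{o(1)}$?

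\que
Suppose that color refinement gives all vertices of a graph different colors, perhaps after linearly many rounds. Is there an isomorphism test of subpolynomial depth for such graphs that does not rely on the classification of finite simple groups?

\end{document}
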